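\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\gB}{\mathfrak B}\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}\newcommand{\bB}{\mathbb B}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\ve}{\varepsilon}
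\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\KL}{KL}\DeclareMathOperator{\spn}{span}

\title[Extra invariance via conditional entropy]{Extra invariance for generalized u-Gibbs states via conditional entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brown, Eskin, Filip and Rodriguez Hertz proved that a generalized u-Gibbs state satisfying the QNI condition is invariant in additional unstable directions. We give a short proof, for the same class of flows and measures. It is based on conditionally independent resampling and the chain rule for entropy. It needs no stopping times, bilipschitz estimates, matching of orbits, or synchronization of exponents.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a short proof of the main technical theorem of \cite{BEFRH}, stated in \S4.1 there.

\subsection{The main theorem}
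Let $\nu$ be an ergodic measure for a smooth flow $g_t$ on a manifold $Q$. Every unstable leaf carries a unipotent group of strictly subresonant maps. The measure is a \emph{generalized u-Gibbs state} if it is Haar along the orbits $U^+[x]$ of a compatible family of subgroups $U^+(x)$. The QNI condition says that these orbits and the center-stable manifolds fail, at some finite order, to be jointly integrable. The standing assumptions are in \S\ref{ss:assumptions} and the definitions in \S\ref{ss:definitions}. Zero exponents and noncompact $Q$ are allowed.

\begin{theorem}[Extra invariance]\label{thm:main}
Let $U^+$ be a nontrivial family of subgroups compatible with $\nu$ and satisfying QNI. Then there is a family $U^+_{new}$ compatible with $\nu$ such that, for almost every $x$,
\[
U^+[x]\subsetneq U^+_{new}[x].
\]
Moreover $U^+(x)\cap U^+_{new}(x)$ acts transitively on $U^+[x]$.
\end{theorem}

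The dimension of the orbits increases, so iteration ends with a compatible family for which QNI fails. This is how the theorem is applied in \cite{BEFRH}. Its variant for skew products is not treated here.

\begin{remark}[On the inclusion]
In \cite{BEFRH} the conclusion is written as an inclusion of groups. Compatible groups are by definition the full stabilizers of their orbits, and with this normalization the inclusion has to be understood on orbits. To see this, multiply the system by a repelling fixed point with coordinate $z$ and a very large exponent. The hypotheses are unchanged. The stabilizer of $U^+[x]\times\{0\}$ contains the shears $(w,z)\mapsto(w,z+p(w))$ for a set of polynomials $p$ cutting out $U^+[x]$, and no larger subset of $\{z=0\}$ is invariant under them. If full stabilizers are not required, our proof does give an inclusion of groups $U_0(x)\subsetneq S^\circ(x)$, with orbits $U^+[x]$ and $U^+_{new}[x]$.
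\end{remark}

\subsection{Outline and general remarks}

\subsubsection{Previous results}
Theorem \ref{thm:main} descends from the exponential drift of Benoist--Quint \cite{BQ} and its development by Eskin--Mirzakhani \cite{EM}, Brown--Rodriguez Hertz \cite{BRH} and Eskin--Lindenstrauss \cite{EL}. The QNI condition and an earlier case of the theorem are due to Katz \cite{Ka}; see also \cite{EPZ,ALOS} and the survey \cite{Fi}. B\'enard--Zhang \cite{BZ} obtain rigidity for random walks by a different method, under gap and pinching hypotheses. The only proof of Theorem \ref{thm:main} known to us is the original one. It occupies \S\S5--12 and five appendices of \cite{BEFRH}, and imports much of \cite[\S\S8--10]{EM}.

\subsubsection{Resampling}
Sample a point $x$, and a point $y$ on its $U^+$-orbit. An observer is told the local stable leaf of $x$ and the itinerary of $y$ up to time $t$. Let $(x',y')$ be a second sample, conditionally independent given these data. The four points form the configuration that is built by hand in \cite{BEFRH}. Here, however, each of them has law exactly $\nu$, and $t$ is deterministic. So all Lusin conditions hold automatically, and nothing needs to be matched.

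The proof has three steps.
\begin{enumerate}
\item Under QNI, the observer gains information about $x$ at a linear rate (\S\ref{sec:qni}). So $g_ty$ and $g_ty'$ often lie on visibly different orbits.
\item For most $t$, a certain leafwise measure at $g_ty$ can be predicted from data that the two samples share (\S\ref{sec:compare}). So they see the same leafwise measure. This replaces the synchronization of exponents.
\item Resampling along several branches at once moves the displacement into a normalizer, where equality of leafwise measures means invariance (\S\S\ref{sec:normalizer}--\ref{sec:end}).
\end{enumerate}

\subsubsection{Sources of the ideas}
We use the definitions of \cite{BEFRH} but none of its lemmas. The outside inputs are the standard facts in \S\ref{ss:facts} and elementary information theory \cite{CT}. Several ideas are borrowed.

Spreading a small total entropy over many scales comes from Hochman--Shmerkin \cite{HS} and Hochman \cite{Ho}. Ren--Shen \cite{RS} used that circle of ideas for a dichotomy of the same flavor, for Weierstrass functions. Approximation by polynomials on stable leaves is the core of the factorization method; we need it only for one scalar function. Drift into a normalizer goes back to Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}. Replacing a group by the algebraic hull of a leafwise measure is familiar from \cite{EiL}. Section \ref{sec:normalizer} is an entropy version of the inert subspaces of \cite[\S8]{EM}, and \S\ref{sec:end} follows \cite{EM,BEFRH}.

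\subsubsection{Notation}
The atom of a partition $\cZ$ containing $x$ is $\cZ[x]$, and $\cZ\le\cZ'$ means that $\cZ'$ is finer. To \emph{sample from an atom} is to use its conditional measure. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. The letters $c,C$ denote positive constants that may change from line to line.

\section{Technical preliminaries}

\subsection{Assumptions on the space and the measure}\label{ss:assumptions}
The setting is that of \cite[\S2]{BEFRH}. The flow is $C^\infty$, and $Q$ carries charts $\exp_q$ and a function $\phi\ge2$ with uniformly continuous logarithm. For each $k$, a power of $\phi$ bounds the inverse radius and the $C^k$ norm of the charts, and the $C^k$ norm of $g_t$ for $|t|\le1$. The measure $\nu$ is an ergodic invariant probability with $\log\phi\in L^1(\nu)$. Bundles of flags in jet bundles of $Q$ have compact fibers, so they inherit these bounds.

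The family $U^+$ is defined on a finite equivariant measurable cover $X\to Q$, with an ergodic lift of $\nu$, again called $\nu$. The leaves $\cW^u[x]$, $\cW^s[x]$ lift to $X$, and so do Markov partitions $\gB_0$, $\gB_0^-$ subordinate to them. Their atoms are open, relatively compact subsets of leaves, and project bijectively to atoms in $Q$. The atoms
\[
\gB_t[x]=g_{-t}\gB_0[g_tx],\qquad \gB_t^-[x]=g_t\gB_0^-[g_{-t}x]
\]
decrease with $t$. They shrink to $x$ as $t\to\infty$ and exhaust the leaf as $t\to-\infty$. We use nothing else about $X$. After rescaling time, we may assume that $g=g_1$ is ergodic.

\subsection{Standard facts}\label{ss:facts}
The following hold on $Q$ and on the flag bundles above, for the image of $\nu$ under any equivariant measurable map from $X$. Where the references assume compactness, they use it only to obtain the charts of (F1). A function is \emph{tempered} if it grows subexponentially along almost every orbit.

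\smallskip\noindent\textbf{(F1) Lyapunov charts} \cite{BP,LY,PS}.
For every $k$ and small $\ve>0$ there are charts at almost every point, with tempered inverse size and distortion, in which $g^{\pm1}$ is $e^C$-Lipschitz and the following holds. Suppose that $g^sp'$ lies in the chart at $g^sp$ for $0\le s\le t$. In these charts, let $d_s$ be the distance between the two points, and $d_s^\perp$ the distance from $g^sp'$ to the local unstable manifold of $g^sp$. Then
\begin{equation}\label{eq:shadow}
d_s^\perp\le Ce^{\ve s}d_0,\qquad d_s\le C\big(e^{\ve t}d_0+e^{-c(t-s)}\big).
\end{equation}
Also $p'$ is within $Ce^{-ct}$ of a $C^k$ center-stable disc through $p$. For $\ve$ small, $c$ can be any number below the smallest positive exponent. The jets of these discs at $p$ do not depend on any choices. We write $\cW^{cs}_{loc}[p]$ for a measurably chosen smooth disc with these jets.

\smallskip\noindent\textbf{(F2) Ma\~n\'e partitions} \cite{Ma}, \cite[\S2.4]{LY}.
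Given such charts, there are a partition of finite entropy and a set $\Gamma$ of positive measure with the following property. If $p,p'$ have the same itinerary on $[0,t)$ and $p$ visits $\Gamma$ in that interval, then $g^sp'$ lies in the half-size chart at $g^sp$ for $0\le s\le t$. (Partition $\Gamma$ into cells that are exponentially small in the forward and backward return times.)

\smallskip\noindent\textbf{(F3) Subordinate partitions} \cite{LS}, \cite[\S3]{LY}.
There are Markov partitions for $g$, subordinate to the unstable and to the stable leaves, with the properties listed in \S\ref{ss:assumptions} at integer times. Any such unstable partition $\xi$ has $H(g^{-1}\xi\mid\xi)<\infty$.

\smallskip\noindent\textbf{(F4) Normal forms} \cite[Theorems 2.3 and 2.5]{KS}.
Almost every stable or unstable leaf has smooth global coordinates, centered at the base point and with tempered derivatives, in which the dynamics is a subresonant polynomial map. Here a coordinate with exponent $\lambda$ has weight $|\lambda|$, and a map is \emph{subresonant} if composition with it does not increase the weight of polynomials. Coordinates centered at two points of one leaf differ by a subresonant map.

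\smallskip
We also use the following principle several times.

\smallskip\noindent\textbf{(M) Monotonicity.}
Suppose that a subspace attached to the atoms of a Markov partition can only shrink, or can only grow, on passing to a subatom. Then it does not change, because its dimension is stationary. Hence it is equivariant.

\subsection{Couplings}\label{ss:couplings}
We consider random configurations, indexed by $n\to\infty$, in which every point has law $\nu$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$, uniformly in the time parameters. The symbol $O(1)$ denotes a tight family of random variables.

Any measurable function of a point with law $\nu$ is $O(1)$, however that point depends on the others. Likewise, Oseledets' theorem holds in probability for every measurable norm, and a tempered function is $e^{o(n)}$ along orbit segments of length $Cn$.

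Every sequence of couplings of $\nu$ with itself has a subsequence that converges on measurable rectangles. We call the limit a \emph{limit coupling}. By Lusin's theorem, the law of $(\varphi(z),\varphi(z'))$ then converges weakly for every measurable map $\varphi$ to a Polish space. In particular, closed conditions on such data pass to the limit.

\subsection{The invariance principle}
The next lemma is due to Ledrappier \cite{Le}; see also \cite{AV}. We include a proof that needs no integrability of the holonomy.

\begin{lemma}[Invariance principle]\label{lem:IP}
Let $V$ be a linear cocycle with a single exponent, and $S\subset V$ an invariant measurable subbundle. Suppose $V$ has a stable holonomy: measurable linear isomorphisms between fibers over the same stable leaf, defined on a conull set, which compose correctly and commute with $g$. Then on a conull set the holonomy preserves $S$. The same holds for unstable leaves.
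\end{lemma}

\begin{proof}
Trivialize $V$ so that the holonomy is the identity on the atoms of $\gB_0^-$. Then $S$ is a map to a Grassmannian. The matrix $A_j(x)$ of $g^j\colon V(g^{-j}x)\to V(x)$ is $\gB^-_j$-measurable, and $\|A_j\|\|A_j^{-1}\|=e^{o(j)}$ in probability.

Suppose $S$ is not $\gB_0^-$-measurable. Then there are an integer $m$ and a finite partition $\Xi$ of the Grassmannian, with null boundaries, such that
\[
b=I(\Xi[S];\gB_m^-\mid\gB_0^-)>0.
\]
Let $S_n$ be $S$ rounded to precision $e^{-\ve n}$, so $H(S_n)\le C\ve n+C$. For $0\le j\le n$ we have $S(g^{-j}x)=A_j(x)^{-1}S(x)$. So $S_n$ and $\gB_j^-$ together determine $\Xi[S(g^{-j}x)]$ w.h.p. By Fano's inequality,
\[
I(S_n;\gB^-_{j+m}\mid\gB^-_j)\ge b-o(1).
\]
Summing over $j=0,m,2m,\dots$ gives $H(S_n)\ge(b/m-o(1))n$. This is absurd for small $\ve$.
\end{proof}

\begin{corollary}[Stable pairs]\label{cor:stable}
Let $S$ be an invariant measurable subbundle of the pullback to $X$ of a jet bundle $V$. On a conull set, if $x'\in\cW^s[x]$, then $S(g^sx)$ and $S(g^sx')$ approach each other exponentially fast.
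\end{corollary}

\begin{proof}
Let $v'$ lie in the Oseledets space $V^\lambda(x')$. Read in the charts along the orbit of $x$, the sequence $g^sv'$ is an orbit of the cocycle over $x$, up to errors $O(e^{(\lambda-c)s})$ at step $s$. Sum these errors from the past in the Oseledets spaces with exponent below $\lambda$, and from the future in the others. This gives a unique $v\in V^\lambda(x)$ with $g^sv'-g^sv=O(e^{(\lambda-c')s})$, where $c'>0$ depends only on the spectrum. By uniqueness, $v'\mapsto v$ is a holonomy. Apply Lemma \ref{lem:IP} to each $S\cap V^\lambda$.
\end{proof}

\section{Generalized u-Gibbs states and QNI}

\subsection{Definitions}\label{ss:definitions}
In normal coordinates $\zeta_j$ on an unstable leaf, with exponents $\lambda_j$, give the vector field $\prod_i\zeta_i^{m_i}\,\partial_j$ the weight $\lambda_j-\sum_i m_i\lambda_i$. The fields of nonnegative weight span a Lie algebra $\fg$, and those of positive weight span an ideal $\fn$. Both depend only on the leaf. The unipotent group $N=\exp\fn$ is the group $\mathbb G^{ssr}$ of strictly subresonant maps.

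\begin{definition}[Compatible family]\label{def:compatible}
A measurable family of connected subgroups $U^+(x)\subset N$, with orbits $U^+[x]=U^+(x)x$, is \emph{compatible with $\nu$} if:
\begin{enumerate}
\item[(i)] it is equivariant under the flow;
\item[(ii)] the sets $\cB_0[x]=U^+[x]\cap\gB_0[x]$ form a measurable partition, whose conditional measures are proportional to the Haar measure of $U^+[x]$;
\item[(iii)] $U^+(y)=U^+(x)$ for almost every $x$ and Haar-almost every $y\in U^+[x]$;
\item[(iv)] $U^+(x)$ is the largest connected subgroup of $N$ preserving this Haar measure.
\end{enumerate}
It is \emph{nontrivial} if $\dim U^+[x]>0$.
\end{definition}

An orbit of a unipotent group is closed and has a unique invariant measure up to scale. So (iv) says that $U^+(x)$ is the connected stabilizer of the set $U^+[x]$.

We read (ii) and (iii) modulo null subsets of each orbit: the partition is the one into fibers of $x\mapsto(\gB_0[x],U^+[x])$. The partition for the new family in \cite{BEFRH} is constructed in the same way. The wording of (iii) there, with a single conull set, implies ours.

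\begin{definition}[QNI]
Put $\cB_t[x]=U^+[x]\cap\gB_t[x]$. The family satisfies \emph{QNI} if there is $\alpha_0>0$ with the following property. For every $\delta>0$ there are $C,\ell_0>0$ and a compact set $X_\delta$ of measure greater than $1-\delta$ such that, whenever $\ell>\ell_0$ and $x,g_{\pm\ell/2}x\in X_\delta$, a proportion $1-\delta$ of the points $y\in\cB_{\ell/2}[x]$ satisfy
\[
d\big(\cB_0[x''],\cW^{cs}_{loc}[y]\big)\ge Ce^{-\alpha_0\ell}
\]
for a proportion $1-\delta$ of the points $x''\in\gB^-_{\ell/2}[x]$. Here $d$ is the minimal distance in $Q$.
\end{definition}

\subsection{The reduced group}

\subsubsection{Euler fields}
The polynomials of bounded weight on $\cW^u[x]$ form a cocycle whose Oseledets splitting respects products. Choose the normal coordinates $\zeta_j$ in Oseledets spaces, and put
\[
\Lambda(x)=\sum_j\lambda_j\zeta_j\partial_j\in\fg.
\]
This field is canonical and equivariant, and $x$ is its only zero. The operator $-\ad\Lambda(x)$ acts by $\lambda$ on the Oseledets space $\fg^\lambda(x)$. Hence
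\begin{equation}\label{eq:graded}
\text{$\Lambda(x)$ preserves every invariant subbundle of $\fg$ or of $\textstyle\bigwedge^j\fg$.}
\end{equation}

Let $\fl\subset\fn$ be a subalgebra normalized by $\Lambda=\Lambda(x)$. For $v\in\fl$, the equation $e^{\ad Z}\Lambda=\Lambda+v$ can be solved weight by weight. It has a unique solution $Z\in\fl$, which is a universal Lie polynomial in $\Lambda$ and $v$. So $\exp\fl$ acts simply transitively on $\Lambda+\fl$.

A subresonant map is the product of an element of $N$ and a weighted homogeneous map. So (F4) gives $\Lambda(y)\in\Lambda(x)+\fn$ for $y\in\cW^u[x]$. Let $\wp(x,y)\in N$ be the element taking $\Lambda(x)$ to $\Lambda(y)$. It takes $x$ to $y$, and it defines an unstable holonomy on each $\fn^\lambda$.

\subsubsection{The hull of an orbit}
Let $a(x)\subset\fg$ be the smallest affine subspace containing $\Lambda(y)$ for almost every $y\in\cB_0[x]$. Write $a(x)=\Lambda(x)+\fu_0(x)$, with $\fu_0(x)\subset\fn$ a linear subspace. By (M), $a$ and $\fu_0$ are equivariant under the flow and almost everywhere constant along $U^+[x]$.

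\begin{lemma}[Reduced group]\label{lem:reduced}
The space $\fu_0(x)$ is a subalgebra. The group $U_0(x)=\exp\fu_0(x)$ lies in $U^+(x)$ and is transitive on $U^+[x]$. On a conull set, $\wp(x,y)$ takes $\fu_0(x)$ to $\fu_0(y)$ for all $y\in\cW^u[x]$.
\end{lemma}

\begin{proof}
By \eqref{eq:graded}, $\fu_0(x)$ is normalized by $\Lambda(y)$ for almost every $y\in U^+[x]$. It is spanned by differences of these fields, so it is a subalgebra. Each such $\Lambda(y)$ also normalizes $U^+(y)$ and vanishes at $y$, so it is tangent to $U^+[x]$. Hence $U_0(x)\subset U^+(x)$, by (iv).

For almost every $y\in U^+[x]$ we have $\wp(x,y)\in U_0(x)$. So the closed orbit $U_0(x)x$ has positive measure in the connected manifold $U^+[x]$, and equals it. The last assertion is Lemma \ref{lem:IP}.
\end{proof}

Let $K=\exp\fk$ be the normalizer of $U_0$ in $N$, and put
\[
\fm(x)=\fk/\fu_0,\qquad \cA(x)=(\Lambda(x)+\fk)/\fu_0.
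\]
These depend only on the leaf and on $\fu_0(x)$. The group $K$ acts transitively on the affine space $\cA(x)$, and the stabilizer of $a(x)$ is $U_0$. Since $U_0$ acts trivially on $\fm$, the Oseledets splitting of $\fm$ is constant along $U^+[x]$.

\subsection{The lifted system}

\subsubsection{Choice of constants}
Put $\alpha=2\alpha_0+1$. Fix $c_0>0$ below the modulus of every nonzero exponent of $TQ$. Fix $k$ larger than the degrees of the fields in $\fg$, with $c_0k>4\alpha$. Put $T=C_1n$, where $C_1\ge2$ is an integer with $c_0C_1>4\alpha$.

\subsubsection{The lift}
For $\fl\subset\fg$, let $\fl^{(k)}$ be the space of $k$-jets of vector fields on $Q$ that restrict to an element of $\fl$ along the leaf. Then $\fl\cong\fl^{(k)}/0^{(k)}$. Let $\hat x$ record the following subspaces of the jet bundle at $x$:
\begin{itemize}
\item $0^{(k)}$ and $(\spn a(x))^{(k)}$;
\item the flags $\fu_0^{(k)}\subset(\fu_0+\fk^\lambda)^{(k)}$, for all $\lambda$;
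\item the jets of the fields vanishing on $U^+[x]$.
\end{itemize}
This defines an equivariant map $x\mapsto\hat x$ to a product $\hat Q\to Q$ of flag bundles. The point $\hat x$ depends only on the leaf and on the pair $(x,a(x))$. For $\tau\in N$, let $\tau\hat x$ be the point built in the same way from $(\tau x,\tau a(x))$. By Lemma \ref{lem:reduced}, $\hat y=\wp(x,y)\hat x$. Put
\[
E[x]=K\hat x.
\]
For $y\in\cW^u[x]$, we have $\hat y\in E[x]$ exactly when $\fu_0(y)=\fu_0(x)$. The map $a\colon E[x]\to\cA(x)$ is a fibration whose fibers are the orbits of $U_0$.

\begin{lemma}[Lifted leaves]\label{lem:lift}
On a conull set, stable and unstable leaves lift into the stable and unstable leaves of $\hat Q$. The set $E[x]$ is a closed submanifold of $\cW^u[\hat x]$, diffeomorphic to a Euclidean space.
\end{lemma}

\begin{proof}
For stable leaves this is Corollary \ref{cor:stable}. For $\tau\in N$, the map $g^{-s}\tau g^s$ tends to the identity exponentially fast, in coordinates with tempered derivatives. So $N\hat x\subset\cW^u[\hat x]$.

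The action of the unipotent group $K$ on pairs $(x,a)$ is algebraic, so its orbits are locally closed and Euclidean. Thus $E[x]$ meets a neighborhood of $\hat x$ in $\cW^u[\hat x]$ in a closed submanifold. By recurrence, the forward images of such neighborhoods exhaust the leaf.
\end{proof}

\subsubsection{Partitions}
Let $\xi$ and $\eta$ be the joins of $\gB_0$ and $\gB_0^-$ with partitions given by (F3) on $\hat Q$. We regard their atoms as open, relatively compact subsets of leaves of $\hat Q$. Put
\[
\xi_s=g^{-s}\xi,\qquad\eta_s=g^s\eta,\qquad\cU_s=\xi_s\vee a,\qquad\cE_s=\xi_s\vee\fu_0,
\]
and omit the index $0$. With high probability, the atoms of $\xi_n$ and $\eta_n$ have diameter at most $e^{-c_0n}$ in $Q$, and at most $e^{-cn}$ in $\hat Q$. The conditional measures of $\cU_s$ are restrictions of Haar measure.

Let $x$ have law $\nu$, and sample $y\in\cU_n[x]$ and $x''\in\eta_n[x]$ independently. The new atoms have positive conditional measure in $\cB_n[x]$ and $\gB^-_n[x]$. So the law of $(x,y,x'')$ has density $O(1)$ with respect to the law defined by the old atoms. Therefore QNI gives
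\begin{equation}\label{eq:QNI}
d\big(\cB_0[x''],\cW^{cs}_{loc}[y]\big)\ge e^{-\alpha n}\qquad\text{w.h.p.}
\end{equation}

\subsection{Leafwise measures}
The conditional measures of the $\cE_{-s}$ fit together into a Radon measure $\nu_x^E$ on $E[x]$, defined up to scale. Choose Haar measures $\theta_a$ on the fibers of $E[x]\to\cA(x)$, equivariantly under $K$. By compatibility,
\[
\nu^E_x=\int\theta_a\,d\mu(a)
\]
for a Radon measure $\mu$ on $\cA(x)$. Let $\mu_x$ be its translate by $-a(x)$. This is a measure on $\fm(x)$ whose support contains $0$. Up to scale, it is equivariant and constant along $U^+[x]$.

Define the measurable partition $\cR$ by
\[
y\in\cR[x]\iff y\in\xi[x]\ \text{ and }\ \wp(x,y)_*\mu_x\propto\mu_y,
\]
and put $\cR_s=g^{-s}\cR$. Since $U_0$ acts trivially on $\fm$, we have $\cR\le\cU$.

\section{Entropy and the main propositions}

\subsection{Setup}
Take charts as in (F1) on $Q$ and on $\hat Q$. Choose $\ve$ so small that $e^{\ve T}$ times the diameter bound $e^{-cn}$ is still exponentially small. Fix a partition $\cP$ of $X$, of finite entropy, such that:
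\begin{enumerate}
\item[(P1)] it satisfies (F2) for both systems of charts;
\item[(P2)] $\xi_1\le\xi\vee\cP$;
\item[(P3)] it refines a labeling of the sheets of $X\to Q$ that is constant on the atoms of $\gB_0$.
\end{enumerate}
For (P2), label the atoms of $\xi_1$ inside each atom of $\xi$ in order of decreasing conditional measure. These labels have finite entropy by (F3).

Write $P_J(x)=(\cP[g^sx])_{s\in J}$, and let $\cP^-$ be the partition by $P_{(-\infty,0)}$. By (P3), if $z,z'$ have the same past itinerary and project to the same unstable leaf of $Q$, then $z'\in\xi_{-s}[z]$ for some $s$.

Let $\cZ$ be one of $\cU,\cE,\cR,\cR\vee\cE$. Then $\cZ_s=\cZ\vee\xi_s$ for $s\ge0$. So (P2) gives
\begin{equation}\label{eq:past}
\cZ_{-s}\vee\cP^-=\cZ\vee\cP^-\qquad(s\ge0).
\end{equation}
Define $h(\cZ)=H(\cP\mid\cZ\vee\cP^-)$. By the chain rule,
\begin{equation}\label{eq:lower}
H(P_{[0,t)}\mid\cZ)\ge t\,h(\cZ).
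\end{equation}
All upper bounds on entropy will come from the next lemma.

\begin{lemma}[Resampling]\label{lem:resample}
Let $z_n$ have law $\nu$. Let $\cG_n$ be $\sigma$-algebras that determine $P_{[-s_n,0)}(z_n)$, where $s_n\to\infty$. Let $z_n'$ be a conditionally independent copy of $z_n$ over $\cG_n$. Suppose that, in every limit coupling, almost every pair lies in a common atom of some $\cZ_{-s}$. Then
\[
\limsup_n H(\cP[z_n]\mid\cG_n)\le h(\cZ).
\]
\end{lemma}

\begin{proof}
Pass to a limit coupling. Almost every pair has the same past itinerary. By \eqref{eq:past}, it lies in one atom of $\cZ\vee\cP^-$. For any finite partition $\Xi\le\cZ\vee\cP^-$,
\[
H(\cP[z_n]\mid\cG_n)=H(\cP[z_n]\mid\cG_n,z_n')\le H(\cP[z_n]\mid\Xi[z_n'])\longrightarrow H(\cP\mid\Xi).
\]
Now take the infimum over $\Xi$.
\end{proof}

\subsection{The main propositions}
Theorem \ref{thm:main} is deduced in \S\ref{sec:end} from two inequalities.

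\begin{proposition}[QNI produces entropy]\label{prop:A}
If QNI holds, then $h(\cR)>h(\cU)$.
\end{proposition}

\begin{proposition}[Passing to the normalizer]\label{prop:B}
If $h(\cR)>h(\cU)$, then $h(\cR\vee\cE)>h(\cU)$.
\end{proposition}

The first is proved in \S\S\ref{sec:qni}--\ref{sec:compare} and the second in \S\ref{sec:normalizer}.

\section{Information from QNI}\label{sec:qni}

\subsection{Setup}
In this section and the next, $x$ has law $\nu$ and $y$ is sampled from $\cU_n[x]$. Let $\cG_t$ be the $\sigma$-algebra generated by $\eta_n[x]$ and $P_{[0,t)}(y)$.

\subsection{A linear lower bound}

\begin{proposition}[Linear information]\label{prop:info}
For large $n$,
\[
I\big(x;P_{[0,T)}(y)\mid\eta_n[x]\big)\ge cn.
\]
\end{proposition}

\begin{proof}
Let $(x',y')$ be a conditionally independent copy of $(x,y)$ over $\cG_T$, and let $x''$ be as in \eqref{eq:QNI}. Given $(x,y)$, the point $x'$ is distributed as $x$ given $\cG_T$, and $x''$ as $x$ given $\eta_n[x]$. So the mutual information equals the relative entropy of the law of $(x,y,x')$ with respect to that of $(x,y,x'')$. It suffices to find an event of probability at least $1/2$ for the first triple and at most $e^{-cn}$ for the second.

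\emph{Step 1: a smooth function.}
Write $\cW^{cs}_{loc}[y]=\{F=0\}$, with $F$ a submersion. A lifted point determines the $k$-jet of its $U^+$-orbit, and hence a polynomial graph in the coordinates at $x$. This graph depends smoothly on the lifted point. Extend it to a smooth family of graphs $\Sigma(p)$, for $p$ near $\hat x$ in $\hat Q$.

The tangent space to $U^+[x]$ at $y$ is unstable, so $F$ is an immersion on $\Sigma(p)$ near $x$. Let $f(p)$ be the minimum of $|F|^2$ on that piece of $\Sigma(p)$. By the implicit function theorem, $f$ is smooth near $\hat x$. The inverse size of its domain and each of its $C^j$ norms are $O(1)$. With probability $o(1)$ the domain does not contain $\eta_n[x]$, and in that case we put $f=1$.

For $p=\hat x'$ or $\hat x''$, the minimum is attained within $O(e^{-c_0n})$ of $x$. There $\Sigma(p)$ and the true orbit are $O(e^{-c_0kn})$ apart. So \eqref{eq:QNI} gives $f(\hat x'')\ge e^{-3\alpha n}$ w.h.p., and therefore
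\begin{equation}\label{eq:big}
\|f\|_{L^2(\eta_n[x])}\ge\tfrac12e^{-3\alpha n}\qquad\text{w.h.p.}
\end{equation}
On the other hand, $y'\in U^+[x']$ has the same itinerary as $y$. By (F1) and (F2), it is within $O(e^{-c_0T}+e^{-c_0kn})$ of $\cW^{cs}_{loc}[y]$. Hence
\begin{equation}\label{eq:small}
f(\hat x')\le e^{-5\alpha n}\qquad\text{w.h.p.}
\end{equation}

\emph{Step 2: porosity.}
Fix $k'$ so large that, w.h.p., $f$ differs on $\eta_n[x]$ by at most $e^{-6\alpha n}$ from its Taylor polynomial $\varphi_0$ of degree $k'$, taken in normal coordinates on $\cW^s[\hat x']$. Fix a weight bound that admits all polynomials of this degree.

For $z\in X$, let $V(z)$ be the space of polynomials on $\cW^s[\hat z]$ within this weight bound, modulo those vanishing almost everywhere on $\eta[z]$. By (F4) and (M), $V$ is a cocycle with finite exponents. Give $V(z)$ the norm of $L^2(\eta[z])$.

A unit vector $\varphi\in V(z)$ has a representative that is bounded by some $M(z)$ and is $M(z)$-Lipschitz on the atom. So $|\varphi|\ge1/2$ on a proportion at least $3/(4M(z)^2)$ of the atom. Since subatoms shrink to points, there are $m$, $\delta>0$ and a set $\Gamma'$ of measure greater than $0.9$ with the following property. For every $z\in\Gamma'$ and every unit $\varphi\in V(z)$, a proportion $\delta$ of $\eta[z]$ is covered by atoms of $\eta_m$ on which $|\varphi|\ge1/4$.

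Call an atom of $\eta_j$ inside $\eta_n[x]$ \emph{porous} if a proportion $\delta$ of it is covered by atoms of $\eta_{j+m}$ on which $f>e^{-5\alpha n}$ almost everywhere. As $V$ has finite exponents, for $n\le j\le2n$ we have, w.h.p.,
\[
\|\varphi_0\|_{L^2(\eta_j[x'])}\ge e^{-C(j-n)-o(n)}\|\varphi_0\|_{L^2(\eta_n[x'])}.
\]
Fix $\kappa>0$ small. By \eqref{eq:big}, the left side is at least $e^{-4\alpha n}$ when $j\le n+\kappa n$. If in addition $g^{-j}x'\in\Gamma'$, then $\eta_j[x']$ is porous. So for each such $j$, the atom $\eta_j[x']$ is porous with probability at least $0.9-o(1)$.

\emph{Step 3: the event.}
Consider the indices $j=n,n+m,\dots$ up to $n+\kappa n$. Let $\Omega$ be the event that the third point $z$ of the triple has $f(\hat z)\le e^{-5\alpha n}$, and that $\eta_j[z]$ is porous for at least half of these indices. For $z=x'$, it has probability at least $1/2$, by \eqref{eq:small} and Markov's inequality.

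For $z=x''$, condition on $(x,y)$ and reveal the atoms $\eta_j[x'']$ one after another. Each porous atom gives a conditional probability at least $\delta$ of falling into a subatom where $f>e^{-5\alpha n}$. So $\Omega$ has probability at most $(1-\delta)^{\kappa n/2m}$.
\end{proof}

\begin{corollary}[Times of excess entropy]\label{cor:excess}
There is $c_1>0$ such that, for large $n$, at least $c_1n$ of the times $t\in[n,T)$ satisfy
\begin{equation}\label{eq:excess}
H(\cP[g^ty]\mid\cG_t)\ge h(\cU)+c_1.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:lower}, $H(P_{[0,T)}(y)\mid x)\ge(T-n)h(\cU)$. So the proposition gives
\[
\sum_{0\le t<T}H(\cP[g^ty]\mid\cG_t)\ge(T-n)h(\cU)+cn.
\]
If $n-t\to\infty$, then $\cP[g^ty]=\cP[g^tx]$ w.h.p. Also $H(\cP[g^tx]\mid\eta_n[x])=H(\cP\mid\eta_{n+t})\to0$. So the terms with $t<n$ contribute $o(n)$. Every term is at most $H(\cP)$, and the claim follows.
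\end{proof}

\section{Comparing leafwise measures}\label{sec:compare}

\subsection{Setup}
Let $n\le t<T$, and let $(x',y')$ be a conditionally independent copy of $(x,y)$ over $\cG_t$. The four lifted points are within $e^{-cn}$ of each other w.h.p. Our goal is to show that, for most $t$, the points $g^ty$ and $g^ty'$ are asymptotically in the same atom of some $\cR_{-s}$.

\subsection{Distortion}
Each $\fm^\lambda$ is the pullback of a tautological quotient bundle on $\hat Q$, which is a smooth cocycle. For nearby $p,p'\in\hat Q$, let $\iota(p,p')$ identify the fibers of each of these bundles by orthogonal projection, in the coordinates at $p$. Put $\Psi=\iota(\hat x,\hat x')$. Since $\fm(x)=\fm(y)$ and $\fm(x')=\fm(y')$, we can transport $\Psi$ along either pair of orbits:
\[
\Psi^x_s\colon\fm(g^sx)\to\fm(g^sx'),\qquad\Psi^y_s\colon\fm(g^sy)\to\fm(g^sy').
\]

\begin{lemma}[Distortion]\label{lem:distortion}
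With high probability, $\|\Psi^x_s-\iota(g^s\hat x,g^s\hat x')\|\le e^{-cn}$ for $0\le s\le T$. Every limit coupling of $(g^ty,g^ty')$ is carried by pairs $(z,z')$ in a common atom of some $\xi_{-s}$. Along the corresponding subsequence, $\Psi^y_t$ converges in law, jointly with the pair, to the map induced by $\wp(z,z')$.
\end{lemma}

\begin{proof}
Take either pair of orbits $p_s,p_s'$, at distance $d_s$, and the corresponding maps $\Psi_s$. Work on one $\fm^\lambda$, in an $\ve'$-Lyapunov norm with $\ve'$ small. Put $\Delta_s=\|\iota(p_s,p_s')^{-1}\Psi_s-1\|$. The cocycle is smooth and has a single exponent. So, as long as $\Delta_s\le1$,
\[
\Delta_{s+1}\le e^{2\ve'}\Delta_s+C_sd_s,
\]
with $C_s$ tempered. In both cases $\Delta_0\le e^{-cn}$. For the orbits of $x,x'$ we have $d_s\le e^{-cn}$ throughout, and the first claim follows.

For the orbits of $y,y'$, (P1) and \eqref{eq:shadow} give $d_s^\perp\le e^{-cn}$ and $d_s\le e^{-cn}+Ce^{-c(t-s)}$. The first bound puts the limit pair on one unstable leaf, and (P3) gives the second claim. The second bound gives $\Delta_{t-L}\le o(1)+O(e^{-cL/2})$. Conjugation by $g^L$ costs only $e^{2\ve'L}$. Thus
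\[
\Psi^y_t-g^L\,\iota(g^{t-L}\hat y,g^{t-L}\hat y')\,g^{-L}\longrightarrow0
\]
in probability, as first $n\to\infty$ and then $L\to\infty$.

In the limit coupling, $\wp(g^{-L}z,g^{-L}z')$ is exponentially close to the identity. So its action on $\fm^\lambda$ is exponentially close to $\iota$. Conjugating by $g^L$ shows that $g^L\iota(g^{-L}\hat z,g^{-L}\hat z')g^{-L}$ tends to $\wp(z,z')$.
\end{proof}

\subsection{Boxes}

\subsubsection{Coordinates}
Let $r=\dim E[z]$, and let $\bB$ be the closed unit ball of $\mathbb R^r$. By Lemma \ref{lem:lift}, each atom $\cE[z]$ lies in an embedded disc of $E[z]$. So we can choose, as a measurable function of the atom, a chart of $\hat Q$ from a fixed countable family with the following property. A disc of $E[z]$ is the graph of a $1$-Lipschitz map $\gamma_z$ over $2\bB$, and the atom lies in the part of this disc over $\bB$.

Let $u(z)\in\bB$ be the coordinate of $\hat z$, and define
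\[
\Phi_z\colon\bB\to\fm(z),\qquad\Phi_z(u)=a\big(u,\gamma_z(u)\big)-a(z).
\]
For a time $t_0\in[n,T]$, put $x_0=g^{t_0}x$ and $x_0'=g^{t_0}x'$.

\begin{lemma}[Closeness at unit scale]\label{lem:unit}
There is $\beta>0$ such that, w.h.p., $x_0$ and $x_0'$ have the same chart, and on $\bB$,
\[
|\gamma_{x_0}-\gamma_{x_0'}|\le e^{-\beta n},\qquad|\Phi_{x_0'}-\Psi^x_{t_0}\Phi_{x_0}|\le e^{-\beta n}.
\]
\end{lemma}

\begin{proof}
The two points lie in one atom of $\eta_n$, and $\eta_n$ increases to the partition into points. So the charts agree w.h.p.

For $v\in\fk(z)$, let $\psi_z(v)=\tau\hat z$, where $\tau\in K$ takes $\Lambda(z)$ to $\Lambda(z)+v$. Then $\psi_z\colon\fk(z)\to E[z]$ is a fibration, and
\[
g\circ\psi_z=\psi_{gz}\circ g,\qquad a(\psi_z(v))=a(z)+v\bmod\fu_0.
\]
Since $\log\tau$ is a universal Lie polynomial, the Taylor coefficients of $\psi_z$ up to any order $k'$ are smooth functions of finitely many jets at $z$. These are jets of the leaf, of $U^+[z]$, of $\Lambda$, of $\fu_0$ and of the $\fk^\lambda$.

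Let $w=\lfloor\kappa n\rfloor$ with $0<\kappa<1$, and put $x_1=g^{-w}x_0$, $x_1'=g^{-w}x_0'$. By Corollary \ref{cor:stable}, these jets at $x_1$ and $x_1'$ are $e^{-c'n}$-close w.h.p., where $c'>0$ depends on $k'$. (To obtain uniformity, compare both points with a third one sampled from their atom.) By Lemma \ref{lem:distortion}, $\Psi^x_{t_0-w}$ therefore lifts to a linear map $\tilde\Psi\colon\fk(x_1)\to\fk(x_1')$ such that, for small $v$,
\[
d\big(\psi_{x_1}(v),\psi_{x_1'}(\tilde\Psi v)\big)=O(e^{-c'n}+|v|^{k'}).
\]
Apply this on the $g^{-w}$-image of a bounded subset of $\fk(x_0)$, where $|v|\le e^{-cw}$, and push forward by $g^w$. The orbits stay in the charts except during the last $O(1)$ steps, so distances grow by $O(e^{Cw})$. Here $c$ and $C$ do not depend on $k'$. Choose $k'>2C/c$, and then $\kappa$ small. Then $\psi_{x_0}$ and $\psi_{x_0'}\circ g^w\tilde\Psi g^{-w}$ are exponentially close on bounded sets.

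Finally, choose a continuous map $v\colon\bB\to\fk(x_0)$ with $\psi_{x_0}(v(u))=(u,\gamma_{x_0}(u))$ and $v(u(x_0))=0$. The corresponding points of $E[x_0']$ form a connected set through $\hat x_0'$ that is exponentially close to this graph. So they lie on the graph of $\gamma_{x_0'}$. Their images under $a$ are $a(x_0')+\Psi^x_{t_0}\Phi_{x_0}(u)$. Both estimates follow.
\end{proof}

\subsubsection{Rounding}
Put $\rho=e^{-\beta n/(r+2)}$, and fix a $\rho$-net of $\bB$ with $O(\rho^{-r})$ points. The \emph{box} $B(z)$ consists of the chart of $z$ and of the values of $\gamma_z$ on the net, rounded to a grid of mesh $\rho$. The grid is translated at random, independently of everything else. We condition on the translation throughout, and include it in expectations.

The box is a function of $\cE[z]$, and it determines $\gamma_z$ up to $C\rho$. By Lemma \ref{lem:unit}, the probability that the grid separates one of the pairs of values is $O(\rho^{-r-1}e^{-\beta n})=O(\rho)$. Hence
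\begin{equation}\label{eq:samebox}
B(x_0)=B(x_0')\qquad\text{w.h.p.}
\end{equation}

\begin{lemma}[The box is almost as informative as the atom]\label{lem:box}
There is $b>0$ with the following property. Let $z$ have law $\nu$, and let $D$ be the grid cube of side $e^{-bn}$ containing $u(z)$. Then $I(\cE;D\mid B)=o(n)$.
\end{lemma}

\begin{proof}
Let $w=\lfloor\kappa n\rfloor$, with $\kappa$ so small that $e^{Cw}\rho$ is exponentially small, where $e^C$ is the Lipschitz constant in (F1). Let $D_0$ be the grid cube of side $1/n$ containing $u(z)$, so $H(D_0)=O(\log n)$. For $\sqrt n\le s\le w$, let $z'$ be a conditionally independent copy of $z$ over $(B,D_0,P_{[0,s)})$.

Let $p$ be the point of the graph of $\gamma_z$ over $u(z')$. With high probability, it lies on the local unstable manifold of $\hat z$, within $O(\rho)$ of $\hat z'$. By (P1) and induction on $j\le s$, the point $g^jp$ stays within $O(e^{Cj}\rho)$ of $g^j\hat z'$, and remains on the local unstable manifold of $g^j\hat z$. This has two consequences.

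First, $g^sp\in E[g^sz]$, and this submanifold is closed in the leaf. So, using (P3), every limit coupling of $(g^sz,g^sz')$ is carried by pairs in a common atom of some $\cE_{-j}$. Lemma \ref{lem:resample} gives
\[
H(\cP[g^sz]\mid B,D_0,P_{[0,s)})\le h(\cE)+o(1),
\]
uniformly in $s$. Summing over $s$ and subtracting \eqref{eq:lower}, we get $I(\cE;P_{[0,w)}\mid B)=o(n)$.

Second, for $s=w$ the point $p$ is within $O(e^{-cw})$ of $\hat z$. So $|u(z)-u(z')|\le e^{-bn}$ w.h.p., for a suitable $b>0$. As $D$ takes at most $e^{Cn}$ values, Fano's inequality gives $H(D\mid B,D_0,P_{[0,w)})=o(n)$. Therefore
\[
I(\cE;D\mid B)\le I(\cE;P_{[0,w)}\mid B)+H(D_0)+H(D\mid B,D_0,P_{[0,w)})=o(n).\qedhere
\]
\end{proof}

\subsection{Predicting the leafwise measure}
Trivialize $\fm$ measurably, and normalize Radon measures on it by the integral of a fixed bump function at $0$. Write $\mu\approx\mu'$ if their distance, in a metric for the vague topology, tends to $0$ in probability.

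Let $\bar\pi_B$ be the conditional law of $u(z)$ given $B(z)=B$, where $z$ has law $\nu$. Let $A$ be the composition
\[
A\colon\fm(x_0)\xrightarrow{g^{-t_0}}\fm(x)=\fm(y)\xrightarrow{g^t}\fm(g^ty).
\]

\begin{lemma}[Prediction]\label{lem:predict}
Fix $\delta>0$ small enough, and let $t_0\in[n,T]$. For all but $o(n)$ of the times $t\in[t_0+\delta n,t_0+2\delta n]$,
\[
\mu_{g^ty}\approx(A\Phi_{x_0})_*\bar\pi_{B(x_0)}.
\]
\end{lemma}

\begin{proof}
The Oseledets splittings of $\fm(x)$ and $\fm(y)$ coincide. So, w.h.p.,
\begin{equation}\label{eq:A}
\|A\|\le e^{C\delta n},\qquad\|A^{-1}\|\le e^{-c\delta n}.
\end{equation}
We require $C\delta<\min(b,\beta)$.

\emph{Step 1: a reference measure.}
Condition on $\cE[x_0]$, and let $\pi$ be the conditional law of $u(x_0)$. Let $\tilde\pi$ be a measure that gives each cube $D$ the same mass as $\bar\pi_{B(x_0)}$, and is proportional to $\pi$ on each cube of positive $\pi$-measure. By Lemma \ref{lem:box},
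\[
\mathbb E\,\KL(\pi\,\|\,\tilde\pi)=I(\cE;D\mid B)=o(n).
\]
Each $u\in\bB$ determines a point of $\cA(x_0)$. Pulling back by $g^{t_0}$ gives a point $a\in\cA(x)$. Put $\omega_s(a)=\theta_a(\xi_s[x])$. Given $x$, the law of $\hat y$ is the restriction of $\theta_a/\omega_n(a)$ to $\xi_n[x]$, where $a=a(x)$.

Average this kernel against $\pi$ and against $\tilde\pi$, to obtain measures $\bP$ and $\bQ$ on $E[x]$. Mass with $\omega_n(a)=0$ is sent to an extra point. Then $\bP$ is the conditional law of $\hat y$, and
\[
\bP\propto\frac{\omega_{t_0}}{\omega_n}\,\nu^E_x\Big|_{\xi_n[x]},\qquad\mathbb E\,\KL(\bP\,\|\,\bQ)=o(n).
\]

\emph{Step 2: the chain rule.}
Fix $L$ and $L'$. Consider the expected relative entropy of $\bP(\,\cdot\mid\xi_{t-L}[y])$ with respect to $\bQ(\,\cdot\mid\xi_{t-L}[y])$, on the partition $\xi_{t+L'}$. Atoms that are null for $\bP$ are merged into one. By the chain rule, the sum of these quantities over $t$ is at most $(L+L')\,\mathbb E\,\KL(\bP\,\|\,\bQ)=o(n)$.

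By a diagonal argument, we may discard $o(n)$ times so that, at the remaining ones, these quantities tend to $0$ for all fixed $L,L'$. By Pinsker's inequality, the two conditional measures are then close in total variation on $\xi_{t+L'}$.

\emph{Step 3: removing the weights.}
For almost every $x$, the function $\omega_s$ is positive and continuous at $a(x)$. Indeed, the atom is open and relatively compact. Its boundary is null for $\theta_{a(x)}$, because almost every point is interior to its own atom.

As a point ranges over $\xi_{t-L}[y]\cap E[x]$, the image of $a-a(x)$ in $\fm(g^ty)$ ranges over a set of size $O(1)$. By \eqref{eq:A}, the images of this set in $\fm(x_0)$ and in $\fm(g^nx)$ shrink to $0$. So $\omega_{t_0}$ and $\omega_n$ are constant on the atom, up to a factor $1+o(1)$. Hence the normalized restrictions to $\xi_{t-L}[y]$ of
\[
\int\theta_a\,d\mu(a)\qquad\text{and}\qquad\int\theta_a\,d\tilde\pi
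\]
are close in total variation on $\xi_{t+L'}$.

Now apply $g^t$. The atoms $\xi_{-L}[g^ty]$ exhaust $E[g^ty]$ as $L\to\infty$, and the atoms of $\xi_{L'}$ shrink to points as $L'\to\infty$. So the two measures are vaguely close, up to scale. Every function in $C_c(\cA)$ is the fiber integral of a function in $C_c(E)$. Therefore $\mu_{g^ty}\approx(A\Phi_{x_0})_*\tilde\pi$.

Finally, $A\Phi_{x_0}$ maps each cube $D$ to a set of diameter $O(e^{(C\delta-b)n})$. So we may replace $\tilde\pi$ by $\bar\pi_{B(x_0)}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}
Take $\delta<c_1/4$ as in Lemma \ref{lem:predict}. By Corollary \ref{cor:excess}, some window $[t_0+\delta n,t_0+2\delta n]$ with $t_0\in[n,T]$ contains at least $cn$ times $t<T$ satisfying \eqref{eq:excess}. Choose one of them at which Lemma \ref{lem:predict} also holds.

The pairs $(x,y)$ and $(x',y')$ have the same law, so the lemma applies to both. By \eqref{eq:samebox}, it applies with the same measure $\bar\pi_B$. Let $A'$ be the analogue of $A$ for the second pair. By definition $A'\Psi^x_{t_0}=\Psi^y_tA$. So Lemma \ref{lem:unit} and \eqref{eq:A} give
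\[
A'\Phi_{x_0'}=\Psi^y_tA\Phi_{x_0}+o(1)\qquad\text{uniformly on }\bB.
\]
Therefore $\mu_{g^ty'}\approx(\Psi^y_t)_*\mu_{g^ty}$.

By Lemma \ref{lem:distortion}, every limit coupling of $(g^ty,g^ty')$ is carried by pairs in a common atom of some $\xi_{-s}$ that satisfy $\mu_{z'}\propto\wp(z,z')_*\mu_z$. Such pairs lie in a common atom of $\cR_{-s}$. Lemma \ref{lem:resample} and \eqref{eq:excess} now give $h(\cR)\ge h(\cU)+c_1$. \qed

\section{Passing to the normalizer}\label{sec:normalizer}

\subsection{Setup}
Everything in this section takes place on a single unstable leaf. Let $V=\bigwedge^{\dim\fu_0+1}\fg$. Give $V$ and $\fg$ measurable norms that are constant on the atoms of $\xi$. Let $V^{<\lambda}(y)$ be the sum of the Oseledets spaces at $y$ with exponent less than $\lambda$. Define
\[
V^{<\lambda}_{in}(x)=\{v:\ v\in V^{<\lambda}(y)\text{ for almost every }y\in\cU[x]\}.
\]
By (M), this is an invariant subbundle that is constant along $U^+[x]$. By \eqref{eq:graded}, it is preserved by almost every $\Lambda(y)$ with $y\in U^+[x]$. Hence it is preserved by $\fu_0(x)$.

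\begin{lemma}[General position]\label{lem:general}
Let $r=\dim V$, and sample $y_1,\dots,y_r$ independently from $\cU[x]$. Almost surely, $\bigcap_iV^{<\lambda}(y_i)=V^{<\lambda}_{in}(x)$ for every $\lambda$.
\end{lemma}

\begin{proof}
For $v\notin V^{<\lambda}_{in}(x)$, the conditional probability that $v\notin V^{<\lambda}(y)$ is positive. It is a lower semicontinuous function on the projective space of $V/V^{<\lambda}_{in}(x)$. So it has a minimum $p(x)>0$.

Fix such a $v$, and suppose that $Y=\{y:v\in V^{<\lambda}(y)\}$ has positive measure in a typical atom $\cU[x]$. By the martingale theorem, for almost every $y\in Y$ the proportion of $Y$ in $\cU_s[y]$ tends to $1$. But this proportion is at most $1-p(g^sy)$, which contradicts recurrence. So $Y$ is null. Thus each new point almost surely lowers the dimension of the intersection, until it equals $V^{<\lambda}_{in}(x)$.
\end{proof}

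\subsection{Proof of Proposition \ref{prop:B}}
Let $x$ have law $\nu$, and take $y_1,\dots,y_r$ as in the lemma. In this proof, $\cG_s$ is generated by $\cR[x]$ and all the itineraries $P_{[0,s)}(y_i)$. Let $(x',y_1',\dots,y_r')$ be a conditionally independent copy over $\cG_s$.

By (P2), $g^sy_i'\in\cR[g^sy_i]$ for every $i$. So every limit coupling of $(g^sy_1,g^sy_1')$, as $s\to\infty$, is carried by pairs $(z,z')$ in one atom of $\cR$. We claim that also $\fu_0(z)=\fu_0(z')$.

Let $v\in V$ be a unit vector spanning the top exterior power of $\spn a(x')$, and let $\lambda_0$ be the exponent of this line. All estimates below hold w.h.p. The norms at $g^sy_i$ and $g^sy_i'$ agree, and $a(y_i')=a(x')$. So $\|g^sv\|=e^{\lambda_0s+o(s)}$ along the orbit of every $y_i$. Hence
\[
d\big(v,V^{<\lambda}(y_i)\big)\le e^{(\lambda_0-\lambda)s+o(s)}\qquad\text{for all $i$ and $\lambda$.}
\]
By Lemma \ref{lem:general}, the same bound holds for the distance from $v$ to $V^{<\lambda}_{in}(x)$. That space is preserved by $\fu_0(x)$. So the bound also holds for $Zv$, for every unit vector $Z\in\fu_0(x)$. Decomposing $Zv$ in the Oseledets splitting at $y_1$, we obtain
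\[
\|g^s(Zv)\|\le e^{\lambda_0s+o(s)}
\]
along the orbit of $y_1$.

All exponents of $\fu_0$ are positive. So a unit vector $Z'\in\fu_0(g^sy_1)$ has the form $g^sZ$ with $\|Z\|\le e^{-cs}$. Therefore
\[
\|Z'g^sv\|\le e^{-cs+o(s)}\|g^sv\|.
\]
In the limit, every $Z\in\fu_0(z)$ annihilates the top exterior power of $\spn a(z')$, and so normalizes this span. Thus
\[
[Z,\Lambda(z')]\in\fn\cap\spn a(z')=\fu_0(z').
\]
Since $\ad\Lambda(z')$ is invertible on $\fn/\fu_0(z')$, we get $Z\in\fu_0(z')$. The dimensions agree, so the claim follows.

Lemma \ref{lem:resample} now gives $\limsup_sH(\cP[g^sy_1]\mid\cG_s)\le h(\cR\vee\cE)$. By the chain rule, subadditivity and symmetry,
\[
H\big(P_{[0,t)}(y_1),\dots,P_{[0,t)}(y_r)\mid\cR[x]\big)\le t\,\big(r\,h(\cR\vee\cE)+o(1)\big).
\]
The $y_i$ are independent given $\cU[x]$, and $\cR\le\cU$. So by \eqref{eq:lower}, the left side is at least $t\,(h(\cR)+(r-1)h(\cU))$. Hence
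\[
r\,\big(h(\cR\vee\cE)-h(\cU)\big)\ge h(\cR)-h(\cU)>0.\qed
\]

\section{Extra invariance}\label{sec:end}

We now prove Theorem \ref{thm:main}. Put $\cZ=\cR\vee\cE$. By Propositions \ref{prop:A} and \ref{prop:B}, $\cZ\ne\cU$.

Let $S(x)\subset K$ be the closed subgroup preserving the measure $\mu$ on $\cA(x)$ up to scale, and let $S^\circ(x)$ be its identity component. Equivalently, $S(x)$ preserves $\nu^E_x$ up to scale. It contains $U_0(x)$, and it depends only on the leaf and on $\fu_0(x)$. Its construction is canonical, so it is measurable and equivariant under the whole flow.

\subsection{The orbits are larger}
If $y\in\cZ[x]$, then $\wp(x,y)\in K$. Its affine action on $\cA(x)$ takes $a(x)$ to $a(y)$, and its linear part takes $\mu_x$ to a multiple of $\mu_y$. So $\wp(x,y)\in S(x)$, and $y\in S(x)x$.

Suppose that $S^\circ(x)x=U^+[x]$ almost everywhere. The group $S(x)$ normalizes $U_0(x)$ and has countably many components. So $S(x)x$ is a countable union of $U_0(x)$-orbits, and each atom of $\cZ$ is a countable union of atoms of $\cU$.

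Let $p(x)>0$ be the conditional measure of $\cU[x]$ in $\cZ[x]$. Then $p(g^sx)$ is the conditional measure of $\cU[x]$ in $\cZ_s[x]$. This tends to $1$ by the martingale theorem. By invariance of $\nu$, we get $p=1$ almost everywhere, so $\cZ=\cU$. This is a contradiction. By ergodicity, $S^\circ(x)x\supsetneq U^+[x]$ almost everywhere.

\subsection{The invariance is exact}
The group $S^\circ(x)$ scales $\nu^E_x$ by a character. The differential of this character is an equivariant linear functional on $\operatorname{Lie}S^\circ(x)\subset\fn$. The backward dynamics contracts $\fn$, while the norm of the functional is recurrent. So the functional vanishes, and $\nu^E_x$ is $S^\circ(x)$-invariant.

\subsection{Compatibility}
Let $U^+_{new}(x)$ be the connected stabilizer in $N$ of the set $S^\circ(x)x$. Its orbit through $x$ is that set. Conditions (i) and (iv) of Definition \ref{def:compatible} hold by construction.

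The projection of $\nu^E_x$ to $\cW^u[x]$ is an $S^\circ(x)$-invariant Radon measure. Its restrictions give the conditional measures of the partitions $\gB_{-t}\vee\fu_0$. The orbits of $S^\circ(x)$ are closed and countably separated, so this measure disintegrates into Haar measures on them. Almost every point $y$ of such an orbit has $\fu_0(y)=\fu_0(x)$, and hence $S(y)=S(x)$. This gives (iii).

It also shows that the conditional measure of $\nu$ given $(\gB_0[x],U^+_{new}[x],\fu_0(x))$ is the normalized Haar measure on $U^+_{new}[x]\cap\gB_0[x]$. That measure does not depend on the third entry, which gives (ii).

Finally, $U^+(x)\cap U^+_{new}(x)$ contains $U_0(x)$, which is transitive on $U^+[x]$ by Lemma \ref{lem:reduced}. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{thebibliography}{BEFRH}

\bibitem[ALOS]{ALOS} S. Alvarez, M. Leguil, D. Obata, B. Santiago, \emph{Rigidity of U-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$}, J. Eur. Math. Soc. 28 (2026).

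\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge Univ. Press, 2007.

\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BEFRH]{BEFRH} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[BRH]{BRH} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

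\bibitem[CT]{CT} T. Cover, J. Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem[EiL]{EiL} M. Einsiedler, E. Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008).

\bibitem[EL]{EL} A. Eskin, E. Lindenstrauss, \emph{Random walks on locally homogeneous spaces}, preprint, 2018.

\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EPZ]{EPZ} A. Eskin, R. Potrie, Z. Zhang, \emph{Geometric properties of partially hyperbolic measures and applications to measure rigidity}, arXiv:2302.12981.

\bibitem[Fi]{Fi} S. Filip, \emph{Measure rigidity beyond homogeneous dynamics}, arXiv:2512.13865.

\bibitem[Ho]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

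\bibitem[HS]{HS} M. Hochman, P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017); arXiv:1604.03963.

\bibitem[Ka]{Ka} A. Katz, \emph{Measure rigidity of Anosov flows via the factorization method}, arXiv:1910.14091.

\bibitem[Le]{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[LS]{LS} F. Ledrappier, J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, Part I}, Ann. of Math. 122 (1985).

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981).

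\bibitem[MT]{MT} G. Margulis, G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).

\bibitem[PS]{PS} C. Pugh, M. Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989).

\bibitem[Ra]{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[RS]{RS} H. Ren, W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, arXiv:2007.04312.

\end{thebibliography}

\end{document}
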